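\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem,a4wide}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RN}{\mathbb{R}^N}
\newcommand{\n}{\nabla}
\newcommand{\de}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Om}{\Omega}
\newcommand{\oOm}{\overline{\Omega}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Subsonic-sonic solutions to the potential flow problem]
{Subsonic-sonic solutions\\ to the potential flow problem}
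\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study steady irrotational gas flows that are nowhere supersonic, in dimension $N\ge3$. We prove that the flow past a smooth body at the critical Mach number has a Lipschitz continuous velocity up to the body, and that it is sonic at some point of the body. If the body is star-shaped, the flow is smooth and subsonic in the whole open region filled by the gas. For arbitrary weak subsonic-sonic flows we obtain the continuity of the velocity, a description of the sonic set and a Liouville theorem.
\end{abstract}

\maketitle

\section{Introduction}

The steady irrotational motion of an ideal compressible gas is described by a velocity potential $u$, see \cite{Bers58}. Bernoulli's law gives the density as a function $a$ of the squared speed. For a polytropic gas with exponent $\gamma>1$, conservation of mass then leads to the operator
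\begin{equation}\label{gas}
\mathcal Q(u)=-\dv\big(a(|\n u|^2)\n u\big),\qquad a(s)=\Big(\frac{\gamma+1}2-\frac{\gamma-1}2\,s\Big)^{\frac1{\gamma-1}}.
\end{equation}
In these units the flow is subsonic, and $\mathcal Q$ is elliptic, where $|\n u|<1$. At the {\em sonic points}, where $|\n u|=1$, ellipticity is lost in the direction of the flow.

Consider a body placed in a uniform stream of speed $q$. A smooth subsonic flow exists for all $q$ below a {\em critical speed} $\hat q$, and its maximal speed approaches $1$ as $q\uparrow\hat q$. This is due to Shiffman \cite{Sh} and Bers \cite{Bers54} in the plane and, after the work of Finn and Gilbarg \cite{FG}, to Dong and Ou \cite{DO} in space. For nozzles see \cite{DXY,XX}.

These results do not describe the flow at $q=\hat q$. Its existence as a weak solution with bounded measurable velocity was obtained by compensated compactness, in the plane by Chen, Dafermos, Slemrod and Wang \cite{CDSW}, see also \cite{XX}, and in any dimension by Huang, Wang and Wang \cite{HWW}, see also \cite{CHW}. One would like to know whether this limit is a classical flow, and where it is sonic. For plane flows that are assumed to be smooth, the sonic points were studied in \cite{GS,WX16}. Wang and Xin \cite{WX21} constructed Lipschitz continuous subsonic-sonic flows in symmetric plane nozzles and showed that they are sonic only on the wall or at the throat. These works depend on the stream function and are two-dimensional. So is the $\cC^1$ theory of De Silva and Savin \cite{DS} for degenerate convex functionals. In higher dimension, the results of \cite{CF} control the gradient outside a convex set containing the degeneracies, which here gives no information, and strict convexity alone does not imply $\cC^1$ regularity \cite{Mo}. To our knowledge, for $N\ge3$ even the continuity of the critical velocity has remained open.

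The purpose of this paper is to answer both questions in every dimension. Let $N\ge3$, and let $\Om\subset\RN$ be a domain of class $\cC^\infty$ with outer unit normal $n$. We consider
\begin{equation}\label{P}\tag{$\mathcal P$}
\begin{cases}
\dv\big(a(|\n u|^2)\n u\big)=0,\qquad&\text{in }\Om,\\
\n u\cdot n=0,&\text{on }\de\Om,\\
|\n u|\le1,&\text{in }\Om,
\end{cases}
\end{equation}
where the density $a$ and the mass flux $j(t):=t\,a(t^2)$ satisfy
\begin{enumerate}[label=(a\arabic*),ref=a\arabic*]
\setcounter{enumi}{-1}
\item\label{a0} $a:[0,1]\to(0,+\infty)$ is of class $\cC^\infty$;
\item\label{a1} $j'>0$ on $[0,1)$ and $j'(1)=0$;
\item\label{a2} $j''(1)<0$.
\end{enumerate}
These assumptions are in force throughout. They hold for \eqref{gas} and for the isothermal gas $a(s)=e^{(1-s)/2}$. Given an open set $U\subset\RN$, a {\em solution of \eqref{P} in $\Om\cap U$} is a locally Lipschitz function with $|\n u|\le1$ a.e. and
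\[
\int_{\Om\cap U}a(|\n u|^2)\n u\cdot\n\varphi\,dx=0\qquad\text{for all }\varphi\in\cC_0^\infty(U).
\]

Suppose first that $\Om=\RN\setminus K$, with $K$ compact and nonempty, and set
\[
\X:=\big\{v\in L^{2^*}(\Om):\n v\in L^2(\Om)\big\},\qquad 2^*=\frac{2N}{N-2}.
\]
A {\em flow past $K$ with speed $q\in[0,1)$} is a solution $u_q\in qx_N+\X$ of \eqref{P} in $\Om$. There is at most one for each $q$. The critical speed $\hat q$ is the supremum of the $q$ such that, for all $q'\le q$, the flow $u_{q'}$ exists and $\|\n u_{q'}\|_\infty<1$. Our main result reads as follows.

\begin{theorem}\label{main}
One has $0<\hat q<1$, the flow $u=u_{\hat q}$ exists, and
\begin{enumerate}[label=(\roman*)]
\item $\n u$ is Lipschitz continuous on $\oOm$ and tends to $\hat qe_N$ at infinity, and $u_q\to u$ in $\cC^1_{loc}(\oOm)$ as $q\uparrow\hat q$;
\item the sonic set $\Sigma:=\{x\in\oOm:|\n u(x)|=1\}$ is compact and meets $\de K$, and $u\in\cC^\infty(\oOm\setminus\Sigma)$;
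\item if $K$ is star-shaped, in particular if it is convex, then $\Sigma\subset\de K$.
\end{enumerate}
\end{theorem}

For a general body, the sonic points inside the gas are described by the next theorem. It concerns all weak solutions, whether or not they are limits of subsonic flows.

\begin{theorem}\label{weak}
Every solution $u$ of \eqref{P} in $\Om\cap U$ belongs to $\cC^1(\oOm\cap U)$ and is of class $\cC^\infty$, up to $\de\Om$, away from its sonic points. If $x_0\in\Om\cap U$ is sonic, $e=\n u(x_0)$ and $\Pi=x_0+e^\perp$, then $\n u\equiv e$ on the connected component of $\Pi\cap\Om\cap U$ containing $x_0$.
\end{theorem}

Thus the gas can be sonic at an interior point only along a whole flat cross-section, as at the throat of a nozzle. This may be compared with the theorem of Bartnik and Simon \cite{BS} for the Born-Infeld operator, by which light segments extend to the boundary. Theorem \ref{weak} rests on the following Liouville property.

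\begin{theorem}\label{liou}
Every solution of \eqref{P} in $\RN$ is affine.
\end{theorem}

The Lipschitz bound in Theorem \ref{main} comes from an estimate that does not deteriorate as the Mach number tends to one.

\begin{theorem}\label{hess}
For each compact set $E\subset\oOm\cap U$ there is $C=C(N,a,\Om,U,E)$ such that every solution of \eqref{P} in $\Om\cap U$ with no sonic points in $\oOm\cap U$ satisfies $|D^2u|\le C$ on $E$.
\end{theorem}

Hence every limit of subsonic flows, for instance in a smooth nozzle, has a locally Lipschitz velocity up to the wall. We do not know whether the same is true of every weak solution of \eqref{P}.

We follow the scheme that Baldelli, Mederski and Pomponio \cite{BMP} use, after \cite{BDD}, for the Born-Infeld operator. The coefficient is truncated just below the limiting slope $1$, the truncated problem is solved by minimization, and gradient bounds independent of the truncation lead back to the original problem. In gas dynamics a cut-off of the density goes back to Shiffman \cite{Sh}, with estimates that depend on the cut-off. The uniform bounds of \cite{BMP} come from the radial equation, and ours need other arguments. The main one is that, near an almost sonic point, the minimum of a suitable function of $\n u$ along lines parallel to the flow is a supersolution of a {\em uniformly} elliptic equation in the remaining $N-1$ variables. This produces the sonic hyperplanes. Theorem \ref{hess} is then proved by Bernstein's method, with \eqref{a2} replacing the missing ellipticity.

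Section \ref{prel} contains the truncation and some standard tools, and Section \ref{trunc} the uniform estimates. Theorems \ref{liou} and \ref{weak} are proved in Sections \ref{whole} and \ref{gen}. Section \ref{sub} deals with subsonic flows, and Section \ref{crit} with the critical flow past a body.

\section{Preliminaries}\label{prel}

Unless otherwise stated, the constants $c,C>0$ depend only on $N$ and $a$. We write $B_R$ and $B_R'$ for the balls of radius $R$ centred at the origin of $\RN$ and $\R^{N-1}$. Matrices carry the Euclidean product $A:B$ and its norm.

A {\em model domain} is either $\RN$ or, up to a rotation, a set $\{(x_1,x'):x_1>\Gamma(x')\}$, where $\Gamma\in\cC^\infty(\R^{N-1})$ and $|D^i\Gamma|\le1$ for $1\le i\le4$. This class is invariant under translations and under dilations by factors larger than $1$, and the Sobolev inequality holds in it with a uniform constant. After a dilation, a smooth domain agrees with a model domain in the unit ball around any given point of its closure. For a model domain we extend the normal to $\RN$ by $n=(-1,\n\Gamma)/\sqrt{1+|\n\Gamma|^2}$, with $n=0$ if $\Om=\RN$. For $|p|\le1$ the field
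\[
X_p:=p-(p\cdot n)n
\]
is tangent to $\de\Om$, and $\|X_p\|_{\cC^2}\le C$.

Let $\kappa(t):=tj'(t)/j(t)$, which is one minus the square of the Mach number. By \eqref{a0}--\eqref{a2}, $\kappa$ is smooth on $[0,1]$, positive on $[0,1)$, $\kappa(1)=0$, and there is $t_0\in[1/2,1)$ such that
\begin{equation}\label{t0}
\kappa'\le-c\qquad\text{on }[t_0,1].
\end{equation}
Fix smooth nondecreasing functions $\omega_1,\omega_2$ such that $\omega_1(r)=1/2$ for $r\le1/4$, $\omega_1(r)=r$ for $r\ge1$, $\omega_2(r)=0$ for $r\le2$ and $\omega_2(r)=1$ for $r\ge3$. For $0<\theta\le1-t_0$ and $t\ge0$ define
\[
\kappa_\theta(t):=\big(1-\omega_2(t)\big)\Big[\kappa\Big(1-\theta\,\omega_1\Big(\frac{1-t}\theta\Big)\Big)+(t-1)_+^2\Big]+\omega_2(t).
\]
We define $\kappa_0$ in the same way, with $\kappa(\min\{t,1\})$ as the first term in the bracket. Then $\kappa_\theta=\kappa$ on $[0,1-\theta]$, $|\kappa_\theta-\kappa_0|\le C\theta$ and
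\begin{equation}\label{k1}
c\min\{1,(t-1)^2\}\le\kappa_\theta(t)\le C\min\{1,|t-1|+\theta\}.
\end{equation}
For $\theta>0$ the function $\kappa_\theta$ is of class $\cC^{1,1}$, has a positive infimum, and
\begin{equation}\label{k2}
-C\le\kappa_\theta'\le0\quad\text{on }[t_0,1],\qquad 0\le\kappa_\theta'\le2\sqrt{\kappa_\theta}\quad\text{on }[1,2].
\end{equation}
Let $j_\theta$ solve $tj_\theta'=\kappa_\theta j_\theta$ with $j_\theta=j$ on $[0,1-\theta]$, and put
\[
a_\theta(t^2):=j_\theta(t)/t,\qquad\sigma_\theta(p):=a_\theta(|p|^2)p.
\]
We have $c\le a_\theta\le C$ and $|\sigma_\theta(p)-\sigma_0(p)|\le C\theta|p|$. For every $\theta\ge0$ the map $\sigma_\theta$ is of class $\cC^1$. If $p=t\nu$ with $t\ge0$, $|\nu|=1$, then
\[
D\sigma_\theta(p)=a_\theta(t^2)\A_\theta(p),\qquad\A_\theta(p):=P+\kappa_\theta(t)\,\nu\otimes\nu,\qquad P:=I-\nu\otimes\nu.
\]
If also $\bar p=\bar t\bar\nu$, then $|p-\bar p|^2=(t-\bar t)^2+t\bar t|\nu-\bar\nu|^2$, and \eqref{k1} gives
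\begin{equation}\label{mon}
\begin{aligned}
\big(\sigma_\theta(p)-\sigma_\theta(\bar p)\big)\cdot(p-\bar p)
&=\big(j_\theta(t)-j_\theta(\bar t)\big)(t-\bar t)+\tfrac12\big(j_\theta(t)\bar t+j_\theta(\bar t)t\big)|\nu-\bar\nu|^2\\
&\ge c\min\{|p-\bar p|^2,|p-\bar p|^4\}.
\end{aligned}
\end{equation}

For $\theta>0$ the truncated problem is
\begin{equation}\label{Pt}\tag{$\mathcal P_\theta$}
\begin{cases}
\dv\big(a_\theta(|\n u|^2)\n u\big)=0,\qquad&\text{in }\Om,\\
\n u\cdot n=0,&\text{on }\de\Om.
\end{cases}
\end{equation}
It is understood in the same weak sense as \eqref{P}, for functions that are locally in $H^1$ up to $\de\Om$, with no constraint on the gradient. The two problems are equivalent for functions with $|\n u|\le1-\theta$. Since \eqref{Pt} is uniformly elliptic, the De Giorgi--Nash and Schauder theories give the following, see \cite[Chapters 4 and 10]{LU} and \cite[Chapter 6]{GT}.

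\begin{lemma}\label{reg}
Let $\Om$ be a model domain and let $u$ solve \eqref{Pt} in $\Om\cap B_1$. Then $u\in\cC^3(\oOm\cap B_1)$, and $u$ is of class $\cC^\infty$ where $|\n u|<1-\theta$. The norm $\|\n u\|_{\cC^1(\oOm\cap B_{1/2})}$ is bounded in terms of $N$, $a$, $\theta$ and an upper bound for $\|\n u\|_{L^2(\Om\cap B_1)}$.
\end{lemma}

Along a solution of \eqref{Pt} we write $\n u=t\nu$, $\A=\A_\theta(\n u)$, $|\xi|_\A^2=\A\xi\cdot\xi$, and
\[
J:=\sigma_\theta(\n u),\qquad H:=D^2u,\qquad h:=H\nu\cdot\nu,\qquad\beta:=|PH|,\qquad L:=\A:D^2.
\]
We also set
\[
S:=\sum_i|\n\de_iu|_\A^2=\beta^2+\kappa_\theta(t)|H\nu|^2,\qquad\text{so that}\qquad|\n J|^2\le CS.
\]
Differentiating $\dv J=0$ and $Lu=0$, we find
\begin{equation}\label{lin}
\dv(a_\theta\A\n\de_iu)=0
\end{equation}
and, where $t>0$,
\begin{equation}\label{drift}
L\de_iu=b\cdot\n\de_iu,\qquad b:=-\kappa_\theta'(t)\,h\,\nu+2\,\frac{1-\kappa_\theta(t)}t\,PH\nu.
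\end{equation}
If $B_R\subset\Om$, testing \eqref{lin} with $\eta^2\de_iu$ for a cut-off function $\eta$ yields
\begin{equation}\label{H1}
\int_{B_{R/2}}|\n J|^2\,dx\le\frac C{R^2}\int_{B_R}|\n u|^2\,dx.
\end{equation}

\begin{lemma}\label{appr}
Let $\Om$ be a model domain and let $u$ solve \eqref{P} in $\Om\cap B_R$. There are solutions $u_\theta$ of \eqref{Pt} in $\Om\cap B_R$ such that $\n u_\theta\to\n u$ in $L^2(\Om\cap B_R)$ as $\theta\to0$. In particular \eqref{H1} holds for $u$, with $J=\sigma_0(\n u)$.
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the closure in $H^1(\Om)$ of the restrictions of functions in $\cC_0^\infty(B_R)$. Let $u_\theta$ minimize the convex and coercive functional $\int_{\Om\cap B_R}\int_0^{|\n v|}j_\theta(t)\,dt\,dx$ over $v\in u+\mathcal H$. We test both equations with $u_\theta-u$. For $d=|\n u_\theta-\n u|$, \eqref{mon} gives
\[
c\int\min\{d^2,d^4\}\,dx\le\int\big(\sigma_0(\n u)-\sigma_\theta(\n u)\big)\cdot\n(u_\theta-u)\,dx\le C\theta\int\big(1+\min\{d^2,d^4\}\big)\,dx.
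\]
So the left hand side tends to $0$, and $d\to0$ in $L^2$.
\end{proof}

\begin{lemma}\label{comp}
Let $\Om_k,\Om$ be model domains with $\mathbf 1_{\Om_k}\to\mathbf 1_\Om$ in $L^1_{loc}$, and let $u_k$ solve \eqref{P} in $\Om_k\cap B_{R_k}$, where $R_k\to+\infty$. Up to a subsequence and additive constants, $u_k$ converges locally uniformly to a solution $u$ of \eqref{P} in $\Om$. For a suitable Lipschitz extension of $u$, $\|\n u_k-\n u\|_{L^2(\Om_k\cap B_R)}\to0$ for every $R$.
\end{lemma}

\begin{proof}
The restriction of $u_k$ to $\Om_k\cap B_{cR_k}$ has a $C$-Lipschitz extension to $\RN$, and we may assume that these extensions converge locally uniformly to some $u$. For $0\le\eta\in\cC_0^\infty(\RN)$, the test function $\eta(u_k-u)$ gives
\begin{multline*}
\int_{\Om_k}\eta\big(\sigma_0(\n u_k)-\sigma_0(\n u)\big)\cdot\n(u_k-u)\,dx\\
=-\int_{\Om_k}(u_k-u)\sigma_0(\n u_k)\cdot\n\eta\,dx-\int_{\Om_k}\eta\,\sigma_0(\n u)\cdot\n(u_k-u)\,dx\to0.
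\end{multline*}
By \eqref{mon} the gradients converge strongly, and we can pass to the limit in the equation.
\end{proof}

Finally, let $\cM^-(Y):=\inf\{A:Y\mid\frac12I\le A\le I\}$ be Pucci's minimal operator.

\begin{lemma}\label{KS}
For every $\mu>0$ there is $r_0=r_0(N,\mu)\in(0,1)$ with the following property. If $w_k\ge0$ are continuous, $\cM^-(D^2w_k)\le\mu^2w_k$ in $B_1'$ in the viscosity sense and $w_k(0)\to0$, then $w_k\to0$ in measure in $B'_{r_0}$.
\end{lemma}

\begin{proof}
Taking block diagonal matrices $A$, we see that $\tilde w_k(y,z)=w_k(y)\cos\mu z$ is a nonnegative viscosity solution of $\cM^-(D^2\tilde w_k)\le0$ for $|y|<1$, $|\mu z|<1$. The weak Harnack inequality of Krylov and Safonov \cite[Theorem 4.8]{CC} gives $\|\tilde w_k\|_{L^{p_0}}\le C(N,\mu)\,\tilde w_k(0)$ on a fixed cube around the origin, for some $p_0>0$.
\end{proof}

\section{Uniform estimates for problem \eqref{Pt}}\label{trunc}

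Our first bound is obtained by De Giorgi's iteration. The energy estimate controls the derivatives of the flux $J$ rather than those of $\n u$, so we apply the Sobolev inequality to functions of $J$.

\begin{proposition}\label{DG}
For every $\delta\in(0,1)$ there is $\eps=\eps(N,a,\delta)>0$ with the following property. Let $\Om$ be a model domain, $|p|\le1$, $l\in\{0,1\}$, and let $u$ solve \eqref{Pt} or \eqref{P} in $\Om\cap B_1$. If
\[
\int_{\Om\cap B_1}\big(|\n u-X_p|-l\big)_+^2\,dx<\eps,
\]
then $|\n u-X_p|\le l+\delta$ a.e. in $\Om\cap B_{1/2}$.
\end{proposition}

\begin{proof}
By Lemma \ref{appr} it is enough to consider \eqref{Pt}. In this proof the constants may depend on $\delta$, but not on $\theta$. Put $V=\n u-X_p$, $z=|V|$ and, for $k\ge0$,
\[
l_k=l+\delta(1-2^{-k-1}),\quad r_k=\tfrac12+2^{-k-1},\quad E_k=\{z>l_k\}\cap\Om\cap B_{r_k},\quad m_k=\int_{E_k}z^2\,dx.
\]
On $E_0$ the quantities $z$, $z-l$, $1+t$ and $1+|J|$ are comparable. In particular $m_0\le C\eps$ and $|E_k|\le Cm_k$.

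\smallskip\noindent{\sc Claim 1:} $\int_{E_{k+1}}|\n J|^2\,dx\le C4^km_k$.

Let $\chi$ vanish on $[0,l_k]$, equal $1$ on $[l_{k+1},+\infty)$ and be affine in between. Take $\eta\in\cC_0^\infty(B_{r_k})$ with $0\le\eta\le1$, $\eta=1$ on $B_{r_{k+1}}$ and $|\n\eta|\le C2^k$, and set $\zeta=\eta\chi(z)$. We multiply \eqref{lin} by $\zeta^2V_i$, sum over $i$ and integrate by parts. Note that $\sum_iV_i\n\de_iu=z\n z+O(z)$. On $\de\Om$ we have $\A n=n$ and $V$ is tangent, so differentiating $\n u\cdot n=0$ along $V$ gives $|HV\cdot n|\le Ctz$. Hence the quantity
\[
\mathcal D:=\int_\Om\big(\zeta^2S+\eta^2\chi\chi'z|\n z|_\A^2\big)\,dx
\]
satisfies
\[
\mathcal D\le C\int_{E_k}\big(2^k\zeta z\sqrt S+\eta^2\chi\chi'z|\n z|_\A\big)\,dx+C\int_{\de\Om}\zeta^2(1+|J|^2)\,d\mathcal H^{N-1}.
\]
To estimate the last term, consider
\[
Y:=n-\frac{(n\cdot J)J}{\max\{|J|^2,j(1/2)^2\}}.
\]
Then $Y=n$ on $\de\Om$ and $|\dv Y|\le C+C|\n J|/(1+|J|)$. Moreover $|Y\cdot\xi|\le C|\xi|_\A$ for all $\xi$, because $Y\perp\nu$ where $t\ge1/2$, while $\A\ge cI$ where $t\le1/2$. Since $z\le2$ where $\chi'(z)\ne0$, the divergence theorem for $\zeta^2(1+|J|^2)Y$ gives
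\[
\int_{\de\Om}\zeta^2(1+|J|^2)\,d\mathcal H^{N-1}\le C\int_{E_k}\big(2^kz^2+\zeta z\sqrt S+\eta^2\chi\chi'z|\n z|_\A\big)\,dx.
\]
By Young's inequality and $\chi'\le C2^k$ we get $\mathcal D\le C4^km_k$, and the claim follows.

\smallskip\noindent{\sc Claim 2:} $m_{k+2}\le C\,256^km_k^{1+2/N}$.

By \eqref{mon}, the subsets
\[
\{(x,\sigma_\theta(\xi)):|\xi-X_p(x)|\le l_{k+1}\}\quad\text{and}\quad\{(x,\sigma_\theta(\xi)):|\xi-X_p(x)|\ge l_{k+2}\}
\]
of $\R^{2N}$ are at distance at least $c8^{-k}$. So there is a $C8^k$-Lipschitz function $\tilde\chi:\R^{2N}\to[0,1]$ equal to $0$ on the first set and to $1$ on the second. Take a cut-off function $\tilde\eta\in\cC_0^\infty(B_{r_{k+1}})$ equal to $1$ on $B_{r_{k+2}}$, with $|\n\tilde\eta|\le C2^k$, and let $g=\tilde\eta\,\tilde\chi(x,J)\sqrt{1+|J|^2}$. This function vanishes outside $E_{k+1}$, and $\n[\tilde\chi(x,J)]=0$ a.e. where $z\ge2$. The H\"older and Sobolev inequalities give
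\[
m_{k+2}\le C\int_\Om g^2\,dx\le C|E_{k+1}|^{2/N}\int_\Om|\n g|^2\,dx\le Cm_k^{2/N}64^k\int_{E_{k+1}}\big(z^2+|\n J|^2\big)\,dx,
\]
and we conclude by Claim 1.

\smallskip
If $\eps$ is small, Claim 2 implies that $m_{2k}\to0$, which is the assertion.
\end{proof}

The next result is the central step. By \eqref{H1}, the flux of a solution of \eqref{P} is locally in $H^1$, so it has traces on hyperplanes.

\begin{proposition}\label{disc}
There is $r_0=r_0(N,a)>0$ with the following property. Let $u_k,u$ solve \eqref{P} in $B_4$, with $\Om=\RN$, and let $\n u_k\to\n u$ in $L^2(B_4)$. Suppose that $x_k\to0$ are Lebesgue points of $\n u_k$ and that $\n u_k(x_k)\to e$, where $|e|=1$. Then the trace of $\sigma_0(\n u)$ on $e^\perp\cap B_{r_0}$ is $\sigma_0(e)$.
\end{proposition}

\begin{proof}
We may assume $e=e_N$, and we write $x=(y,s)\in\R^{N-1}\times\R$. Use Lemma \ref{appr} to replace $u_k$ by a solution of $(\mathcal P_{\theta_k})$ with $\theta_k$ very small, and replace $x_k$ by a nearby point. We can do so keeping $\n u_k\to\n u$ in $L^2$, $x_k\to0$ and $\n u_k(x_k)\to e$. Proposition \ref{DG} with $p=0$ and $l=1$, rescaled, gives numbers $\tau_k\ge\theta_k$ with $\tau_k\to0$ and $|\n u_k|\le1+\tau_k$ in $B_2$. After translating by $x_k$ we may assume $x_k=0$. We work in $B_{3/2}$ and omit the index $k$ for the moment. Define
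\[
W:=2\big((1+\tau)^2-|\n u|^2\big)+|\n u-e|^2,\qquad Z:=W+s^2.
\]
Both summands of $W$ are nonnegative, and $W(0)\to0$ as $k\to+\infty$.

\smallskip\noindent{\sc Claim 1:} there is $\delta_0=\delta_0(N,a)\in(0,1)$ such that, for large $k$,
\begin{equation}\label{LZ}
LZ\le C_0\big(|\n Z|^2+Z+\tau\big)\qquad\text{in }\{Z<\delta_0\},\qquad C_0=C_0(N,a).
\end{equation}
In this set $|Pe|^2\le|\n u-e|^2\le W<\delta_0$. If $\delta_0$ is small and $k$ is large, we have there $t\in[t_0,2]$, $\kappa_\theta(t)\le1$ and $\nu\cdot e\ge3/4$. By \eqref{drift},
\[
LW=-2S+b\cdot\n W,\qquad\n W=-2H(\n u+e)=-2(t+\nu\cdot e)H\nu-2HPe.
\]
Where $t\le1$, \eqref{k2} gives $b\cdot H\nu\ge|\kappa_\theta'|h^2$ and
\[
|b\cdot HPe|\le\sqrt{\delta_0}\,\big(|\kappa_\theta'||h|+C\beta\big)\beta\le C\sqrt{\delta_0}\,\big(|\kappa_\theta'|h^2+\beta^2\big).
\]
As $S\ge\beta^2$, we get $LW\le0$ for $\delta_0$ small. Where $t>1$, \eqref{k2} gives $|b|\le C\sqrt S$, so that $LW\le C|\n W|^2$. Finally $|\n W|^2\le2|\n Z|^2+8Z$ and, by \eqref{k1},
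\[
L(s^2)=2\A e\cdot e\le2|Pe|^2+C\big(|t-1|+\theta\big)\le C(W+\tau).
\]
This proves \eqref{LZ}.

\smallskip\noindent{\sc Claim 2:} the function $m(y):=\min\big\{\delta_0,\min_{|s|\le1}Z(y,s)\big\}$ satisfies
\begin{equation}\label{Lm}
\cM^-(D^2m)\le C_0\big(|\n m|^2+m+\tau\big)\qquad\text{in }B_1'
\end{equation}
in the viscosity sense.

Let $\psi$ be smooth and touch $m$ from below at $y_0$. If $m(y_0)=\delta_0$, then $\psi$ has a local maximum at $y_0$ and the inequality is clear. Otherwise $m(y_0)=Z(y_0,s_0)<\delta_0$ with $|s_0|<1$, and $Z(y,s)-\psi(y)$ has a local minimum at $(y_0,s_0)$. At that point $|\n Z|=|\n\psi|$ and $L\psi\le LZ$. The block of $\A=I-(1-\kappa_\theta)\nu\otimes\nu$ acting on the variables $y$ has eigenvalues in $[1/2,1]$, since $\nu\cdot e\ge3/4$. Hence $\cM^-(D^2\psi)\le L\psi$, and \eqref{Lm} follows from \eqref{LZ}.

\smallskip
By \eqref{Lm}, the function $w=\tau+1-e^{-2C_0m}$ satisfies $\cM^-(D^2w)\le Cw$. Restoring the index, Lemma \ref{KS} shows that $m_k\to0$ in measure in $B_{r_0}'$. If $m_k(y)<\delta_0$, there is $s$ such that $s^2+|\n u_k(y,s)-e|^2\le m_k(y)$. Therefore $J_k=\sigma_{\theta_k}(\n u_k)$ satisfies
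\[
|J_k(y,0)-\sigma_{\theta_k}(e)|\le Cm_k(y)^{1/2}+m_k(y)^{1/4}\|\de_sJ_k(y,\cdot)\|_{L^2(-1,1)}.
\]
By \eqref{H1} the last norm is bounded in $L^2(B_1')$, so $J_k(\cdot,0)\to\sigma_0(e)$ in measure in $B'_{r_0}$. On the other hand $J_k\rightharpoonup\sigma_0(\n u)$ in $H^1(B_{3/2})$, and so the traces converge in $L^2$.
\end{proof}

\section{Problem \eqref{P} in the whole space}\label{whole}

We first consider entire solutions that are sonic on a hyperplane.

\begin{lemma}\label{plane}
Let $u$ solve \eqref{P} in $\RN$. If $|e|=1$ and the trace of $\sigma_0(\n u)$ on $e^\perp$ is $\sigma_0(e)$, then $\n u\equiv e$.
\end{lemma}

\begin{proof}
Again let $e=e_N$ and $x=(y,s)$. As $s\to0$, we have $\sigma_0(\n u)(\cdot,s)\to\sigma_0(e)$ in $L^2_{loc}$, and so $\n_yu(\cdot,s)\to0$ by \eqref{mon}. Thus $u(\cdot,0)$ is constant, say zero. Let
\[
\alpha:=\inf\{u(y,s)/s:y\in\R^{N-1},\ s>0\}\in[-1,1].
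\]
It is enough to prove that $\alpha=1$. Indeed, then $u=s$ for $s>0$, and the same argument applies to $-u(y,-s)$.

Let $(y_k,s_k)$ be a minimizing sequence for $\alpha$. By Lemma \ref{comp}, a subsequence of $u(y_k+s_ky,s_ks)/s_k$ converges to an entire solution. By \eqref{H1}, its flux also has the trace $\sigma_0(e)$ on $\{s=0\}$. Replacing $u$ by this limit, we may assume that
\[
v:=u-\alpha s\ge0\quad\text{for }s\ge0,\qquad v(\cdot,0)=0,\qquad v(0,1)=0.
\]

\noindent{\em Step 1:} $v(\cdot,1)\equiv0$.

We use a barrier argument in the manner of Hopf and Bony \cite{Bony}. Suppose that $v(y_1,1)>0$, and take $r\in(0,1)$ such that $v>0$ on the closed ball of radius $r$ around $(y_1,1)$. Let $R\ge r$ be the largest number for which $v>0$ in the ellipsoid $\{g>0\}$, where
\[
g(y,s):=1-\frac{|y-y_1|^2}{R^2}-\frac{(s-1)^2}{r^2}.
\]
Then $v$ vanishes at a point $x_0=(y_0,s_0)$ of $\{g=0\}$, and $y_0\ne y_1$. Hence $D\sigma_0(\alpha e)\n g\cdot\n g>0$ at $x_0$. For $\Lambda$ large, the function $\psi=\exp\big(\Lambda(g-|x-x_0|^2)\big)-1$ thus satisfies $D\sigma_0(\alpha e):D^2\psi>0$ on a small closed ball $\overline B\subset\{s>0\}$ centred at $x_0$. At the zeros of $v$ on $\de B$ we have $g\le0$, so $\psi<0$. By compactness there is $\delta>0$ such that $v\ge\eps(\psi+\delta)$ on $\de B$ for all small $\eps>0$. For small $\eps$, the function $w=\alpha s+\eps(\psi+\delta)$ also satisfies $\dv\sigma_0(\n w)>0$ in $B$. Testing with $(w-u)_+$ and using \eqref{mon}, we get $w\le u$ in $B$. At $x_0$ this reads $\eps\delta\le0$, a contradiction.

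\smallskip\noindent{\em Step 2:} $\alpha=1$.

The flux is bounded and divergence free, and its trace on $\{s=0\}$ is $j(1)e$. Hence
\[
\int_{B_R'}\big(j(1)-\sigma_0(\n u(y,s))\cdot e\big)\,dy\le CR^{N-2}\qquad\text{for }R>0\text{ and a.e. }s\in(0,1).
\]
The function $j(1)-\sigma_0(p)\cdot e$ is positive for $|p|\le1$, $p\ne e$. So, for every $\eps>0$, there is $C_\eps$ such that $1-p\cdot e\le\eps+C_\eps\big(j(1)-\sigma_0(p)\cdot e\big)$ whenever $|p|\le1$. We take $p=\n u$ and average over $B_R'\times(0,1)$. By Step 1 the mean of $\de_su$ is $\alpha$, so $1-\alpha\le\eps+CC_\eps/R$. Now let $R\to+\infty$ and then $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liou}]
If $\|\n u\|_\infty<1$, then $u$ solves \eqref{Pt} for some $\theta>0$. Lemma \ref{reg}, applied to $u(Rx)/R$ with $R\to+\infty$, gives $D^2u=0$.

Otherwise there are Lebesgue points $z_k$ of $\n u$ such that $\n u(z_k)\to e$, with $|e|=1$. Set $R_k=k(1+|z_k|)$ and $u_k(x)=u(R_kx)/R_k$. By Lemma \ref{comp}, a subsequence converges to an entire solution $u_\infty$. Since $z_k/R_k\to0$, Proposition \ref{disc} applies at every scale, so the flux of $u_\infty$ has the trace $\sigma_0(e)$ on all of $e^\perp$. By Lemma \ref{plane}, $\n u_k\to e$ in $L^2(B_1)$. Proposition \ref{DG}, with $p=e$ and $l=0$, now gives $\|\n u-e\|_{L^\infty(B_{R_k/2})}\to0$.
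\end{proof}

\section{Problem \eqref{P} in a general domain}\label{gen}

A blow-up argument turns Theorem \ref{liou} into a universal modulus of continuity.

\begin{proposition}\label{modulus}
For every $\delta>0$ there is $r=r(N,a,\delta)\in(0,1)$ with the following property. If $\Om$ is a model domain, $0\in\oOm$ and $u$ solves \eqref{P} in $\Om\cap B_1$, then the essential oscillation of $\n u$ in $\Om\cap B_r$ is at most $\delta$.
\end{proposition}

\begin{proof}
Suppose not. After dilations we find model domains $\Om_k$ with $0\in\oOm_k$, radii $R_k\to+\infty$ and solutions $u_k$ in $\Om_k\cap B_{R_k}$ whose gradients oscillate by more than $\delta$ in $\Om_k\cap B_{1/2}$. The curvature of $\de\Om_k$ tends to zero. Along a subsequence, either the sets $\Om_k$ eventually contain any given ball, or they converge to a half-space and the normals $n_k$ converge locally uniformly to its normal $n$. Let $u$ be the limit given by Lemma \ref{comp}.

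In the first case $\n u$ is a constant $p$ by Theorem \ref{liou}, and we may regard $u_k|_{B_1}$ as a solution with $\Om=\RN$. In the second case the even reflection of $u$ solves \eqref{P} in $\RN$, so again $\n u=p$, and $p\cdot n=0$. In both cases the fields $X_p$ associated with $u_k$ converge to $p$ uniformly in $B_1$. Hence $\|\n u_k-X_p\|_{L^2(\Om_k\cap B_1)}\to0$, and Proposition \ref{DG} with $l=0$ gives $\|\n u_k-p\|_{L^\infty(\Om_k\cap B_{1/2})}\to0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weak}]
Proposition \ref{modulus}, applied around each point of $\oOm\cap U$, shows that $u\in\cC^1(\oOm\cap U)$. In particular $\n u\cdot n=0$ holds pointwise on $\de\Om\cap U$. Near a point that is not sonic, $u$ solves \eqref{Pt} for small $\theta$, so it is smooth by Lemma \ref{reg}. Finally, the set $\{x\in\Pi\cap\Om\cap U:\n u(x)=e\}$ is closed in $\Pi\cap\Om\cap U$. It is also open there, by Proposition \ref{disc} applied to a constant sequence and by the injectivity of $\sigma_0$.
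\end{proof}

\begin{remark}
Flat sonic cross-sections do occur. The uniform sonic flow in a straight pipe is a trivial example. Others are obtained by adding dummy variables to the plane flows of \cite{WX21} that are sonic on the whole throat.
\end{remark}

\section{Problem \eqref{P} in the subsonic case}\label{sub}

In Bernstein's method, the ellipticity of $L$ controls all third derivatives of $u$ except the pure one in the direction of the flow. We therefore maximize a convex function of the Hessian with a positive definite derivative, so that the first order condition at the maximum determines the missing derivative. The resulting term has a favourable sign by \eqref{a2}. Near $\de\Om$ we correct the Hessian by a device of Lions, Trudinger and Urbas \cite{LTU}.

\begin{proof}[Proof of Theorem \ref{hess}]
By scaling, it suffices to bound $|D^2u(0)|$ in terms of $N$ and $a$ when $\Om$ is a model domain, $0\in\oOm$ and $U=B_1$. By Theorem \ref{weak} the solution is smooth, and \eqref{drift} holds with $\kappa$ in place of $\kappa_\theta$. We shall fix constants $K_1,K_2,K_3\ge1$ depending only on $N$ and $a$. The constants $c$, $C$ and those in the symbols $O(\cdot)$ do not depend on them.

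\smallskip\noindent{\em Step 1:} the auxiliary function.

Let $\delta=\min\{1/(3K_2),(1-t_0)/2\}$. By Proposition \ref{modulus} and a dilation, we may assume that $u$ is a solution in $\Om\cap B_2$, where $\n u$ and $n$ oscillate by at most $\delta$. If $B_2\subset\Om$, we replace $\Om$ by $\RN$. If $t<t_0$ at some point, then $t\le(1+t_0)/2$ everywhere and Lemma \ref{reg} gives the bound. So we assume $t\ge t_0$, and then $\kappa'(t)\le-c$ by \eqref{t0}. Let $p=\n u(0)$. The boundary condition gives $|p\cdot n|\le2\delta$, and so $V:=\n u-X_p$ satisfies $K_2|V|\le1$. Put
\[
\Psi:=-\frac{K_1}2|\n u|^2+\frac{K_2}2|V|^2,\qquad\xi:=-K_1\n u+K_2V,
\]
so that
\begin{equation}\label{dPsi}
\n\Psi=H\xi+O(1),\qquad\xi=-K_1t\nu+O(1).
\end{equation}
Let $g$ be the vector field orthogonal to $n$ such that $g\cdot\tau=\n u\cdot\de_\tau n$ for all $\tau\perp n$, and set
\[
M:=H+g\otimes n+n\otimes g,\qquad\ell:=K_3\arctan\big(x_1-\Gamma(x')\big),\qquad\eta:=1-|x-e_1/2|^2.
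\]
If $\Om=\RN$, we take $M=H$ and $\ell=0$. The matrix $M-H$ is linear in $\n u$, with coefficients bounded in $\cC^2$.

Let $\bar x$ be a maximum point of $\eta^2e^{\Psi+\ell}\big(|M|+2|\tr M|\big)$ in $\oOm\cap\{\eta\ge0\}$. Since $\Psi$ and $\ell$ are bounded and $\eta(0)=3/4$, it is enough to bound $\eta(\bar x)\lambda$, where $\lambda:=|M(\bar x)|$. We argue by contradiction. If $\eta(\bar x)\lambda$ exceeds a constant depending on $N,a,K_1,K_2,K_3$, then $f:=\ell+2\log\eta$ and $H$ satisfy, at $\bar x$,
\begin{equation}\label{large}
|\n f|\le\lambda,\qquad|D^2f|\le\lambda^2,\qquad K_2\le\lambda,\qquad\lambda/2\le|H|\le2\lambda.
\end{equation}
Changing $u$ into $-u$ if necessary, we assume $\tr M(\bar x)\ge0$. Then, with
\[
\cN:=|M|+2\tr M,
\]
the function $\log\cN+\Psi+f$ is smooth near $\bar x$ and has a local maximum there, and $\lambda\le\cN(\bar x)\le C\lambda$. Observe that
\[
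\de_i\cN=G:\de_iM,\qquad G:=\frac M{|M|}+2I,\qquad I\le G\le3I.
\]
All the following computations are made at $\bar x$, and subscripts of $u$ denote derivatives in fixed directions.

\smallskip\noindent{\em Step 2:} $\bar x\notin\de\Om$, for a suitable $K_3$.

Suppose that $\bar x\in\de\Om$, and let $\tau,\tau'$ be unit tangent vectors. Differentiating $\n u\cdot n=0$ along $\de\Om$ once and twice, we get
\[
Mn\cdot\tau=0,\qquad u_{n\tau}=O(1),\qquad u_{n\tau\tau'}=O(\lambda).
\]
Since $\nu$ is tangent, we have $\A n=n$ and $b\cdot n=O(1)$, while $b=O(\lambda)$. So $b\cdot Hn=O(\lambda)$, and \eqref{drift} gives $u_{nnn}=O(\lambda)$. As $Gn\cdot\tau=0$, the derivatives $u_{nn\tau}$ do not appear in $\de_n\cN$, and $\de_n\log\cN=O(1)$. The vector $\xi$ is tangent, so $\de_n\Psi=O(K_1)$ by \eqref{dPsi}. Moreover $\de_n\eta\le0$, because $\Gamma(0)\le0$, $|D^2\Gamma|\le1$ and therefore
\[
(\bar x-e_1/2)\cdot(-1,\n\Gamma(\bar x'))=\tfrac12-\Gamma(\bar x')+\bar x'\cdot\n\Gamma(\bar x')\ge\tfrac12-\tfrac12|\bar x'|^2\ge0.
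\]
Finally $\de_n\ell\le-K_3$. If $K_3$ is a large multiple of $K_1$, the outer normal derivative of $\log\cN+\Psi+f$ is negative, which is impossible at a maximum.

\smallskip\noindent{\em Step 3:} we have
\begin{equation}\label{LN}
L\log\cN\ge|\kappa'|\big(3h+O(\beta)\big)\de_\nu\log\cN-C\lambda^2-C|\n\log\cN|_\A^2.
\end{equation}

Choose coordinates in which $\nu(\bar x)=e_N$, and let $T^2:=\sum_{i<N}|\de_iM|^2+\kappa|\de_NM|^2$. Every third derivative of $u$ other than $u_{NNN}$ is $O(T+\lambda)$. Denote by $\A^{ij}_m$ the derivatives of $\A^{ij}$ with respect to the gradient variable, and sum over repeated indices. Differentiating $Lu=0$ twice gives
\[
Lu_{kl}=-\A^{ij}_m\big(u_{ij}u_{mkl}+u_{mk}u_{ijl}+u_{ml}u_{ijk}\big)+O(\lambda^3).
\]
Here $\A^{ij}_Nu_{ij}=\kappa'h$ and $\A^{NN}_m=\kappa'\delta_{mN}$. Thus the coefficient of $u_{NNN}$ in $G:LH$ is
\[
-\kappa'\big(G_{NN}h+2G_{kN}u_{Nk}\big)=|\kappa'|G_{NN}\big(3h+O(\beta)\big).
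\]
Since $LM=LH+O(\lambda^2)$ and $G_{NN}u_{NNN}=\de_N\cN+O(T+\lambda)$, we obtain
\[
G:LM=|\kappa'|\big(3h+O(\beta)\big)\de_N\cN+O(\lambda T+\lambda^3).
\]
Write a symmetric matrix as $Y=y\,M/\lambda+Y^\perp$, with $Y^\perp:M=0$. The second derivative of $|M|+2\tr M$ in the direction $Y$ is $|Y^\perp|^2/\lambda$. From $G:Y=y\,\cN/\lambda+2\tr Y^\perp$ and $\cN\ge\lambda$ we get $|Y^\perp|^2\ge c|Y|^2-(G:Y)^2$. Taking $Y=\de_iM$, we find
\[
L\cN\ge G:LM+\frac{cT^2-|\n\cN|_\A^2}\lambda.
\]
We absorb $\lambda T$ by Young's inequality and divide by $\cN$. This gives \eqref{LN}.

\smallskip\noindent{\em Step 4:} conclusion.

By Step 2, $\n\log\cN=-\n\Psi-\n f$. Hence \eqref{dPsi} and \eqref{large} yield
\[
\de_\nu\log\cN=K_1th+O(\lambda),\qquad|\n\log\cN|_\A^2\le CK_1^2S+C\lambda^2.
\]
As $K_1\beta\lambda\le K_1^2S+\lambda^2$, inequality \eqref{LN} becomes
\[
L\log\cN\ge3K_1t|\kappa'|h^2-CK_1^2S-C\lambda^2.
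\]
On the other hand, \eqref{drift} and $b=|\kappa'|h\nu+O(\beta)$ give
\[
L\Psi=-K_1S+K_2\sum_i|\n V_i|_\A^2+b\cdot H\xi+O(1)\ge\frac{K_2}2S-K_1t|\kappa'|h^2-CK_1^2S-C\lambda^2.
\]
By \eqref{large} we have $|Lf|\le C\lambda^2$ and $\lambda^2\le4|H|^2\le8(h^2+S)$. Adding up,
\[
0\ge L(\log\cN+\Psi+f)\ge(cK_1-C)h^2+\Big(\frac{K_2}2-CK_1^2\Big)S.
\]
We choose first $K_1$ and then $K_2$ so that both coefficients are positive. Then $h=S=0$ and $\lambda=0$, in contradiction with \eqref{large}.
\end{proof}

\section{Flow past a body in the critical case}\label{crit}

Now $\Om=\RN\setminus K$ and $x=(y,x_N)$, and the constants may also depend on $K$. Recall that $\X$ is a Hilbert space with the norm $\|\n v\|_2$, in which the restrictions of functions in $\cC_0^\infty(\RN)$ are dense. For $v\in\X$ and $\theta\ge0$, the weak form of the equation for $u=qx_N+v$ is therefore
\begin{equation}\label{ext}
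\int_\Om\big(\sigma_\theta(qe_N+\n v)-\sigma_\theta(qe_N)\big)\cdot\n\varphi\,dx=-\int_{\de\Om}\varphi\,\sigma_\theta(qe_N)\cdot n\,d\mathcal H^{N-1},\qquad\varphi\in\X.
\end{equation}
By \eqref{mon} it has at most one solution. The following lemma is classical \cite{DO}, and we recall its short proof.

\begin{lemma}\label{open}
The set $\mathcal I$ of all $q\in[0,1)$ such that $u_q$ exists and $\|\n u_q\|_\infty<1$ is open in $[0,1)$ and contains $0$.
\end{lemma}

\begin{proof}
For $\theta>0$ the left hand side of \eqref{ext} is a Lipschitz and strongly monotone operator in $v$, uniformly in $q$, and it is continuous in $q$. So \eqref{ext} has a solution $v_{\theta,q}\in\X$ depending continuously on $q$. By Lemma \ref{reg} the gradients $\n v_{\theta,q}$, $q\in[0,1]$, are bounded in $\cC^1(\oOm)$, so they depend continuously on $q$ in $L^\infty$ as well. If $q\in\mathcal I$, choose $\theta$ with $\|\n u_q\|_\infty<1-\theta$. Then $u_q=qx_N+v_{\theta,q}$. For $q'$ near $q$, the function $q'x_N+v_{\theta,q'}$ obeys the same bound, and hence solves \eqref{P}. For $q=0$ we have the solution $u=0$.
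\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{open}, $\hat q>0$. For $q<\hat q$, write $u_q=qx_N+v_q$. Theorem \ref{hess}, applied near $\de K$ and in balls of fixed radius elsewhere, gives
\begin{equation}\label{C2}
|D^2u_q|\le C\qquad\text{in }\oOm,\quad\text{for all }q<\hat q.
\end{equation}
The functions $v_q$ have $C$-Lipschitz extensions to $\RN$, and they tend to $0$ at infinity. Since $\int_{\de\Om}n=0$, taking $\varphi=v_q$ in \eqref{ext} yields
\begin{equation}\label{en}
\int_\Om\big(\sigma_0(\n u_q)-\sigma_0(qe_N)\big)\cdot\n v_q\,dx\le C.
\end{equation}

\noindent{\em Step 1:} $\hat q<1$.

Suppose that $\hat q=1$. For $q\ge1/2$ we use \eqref{mon} with $p=\n u_q$ and $\bar p=qe_N$. The term containing $|\nu-\bar\nu|^2$ is at least $c|\n_yv_q|^2$, so \eqref{en} gives
\[
\int_{\RN}\big(|\n_yv_q|^2+|\de_Nv_q|^4\big)\,dx\le C.
\]
By Troisi's inequality \cite{Tr}, if $\sum_i1/p_i=1+N/m$ with $m<+\infty$, then compactly supported Lipschitz functions satisfy $\|w\|_m\le C\prod_i\|\de_iw\|_{p_i}^{1/N}$. Applying it to $(|v_q|-\eps)_+$ and letting $\eps\to0$, we see that $v_q$ is bounded in $L^m(\RN)$ for $m=4N/(2N-5)$. Along a sequence $q\uparrow1$, by \eqref{C2}, $u_q$ converges to a solution $u=x_N+v$ of \eqref{P}. The function $v$ is Lipschitz and lies in $L^m$, so it tends to $0$ at infinity. But $\de_Nv\le0$ in $\Om$, since $|\n u|\le1$. Hence $v=0$ on every vertical line that misses $K$, and $\n u=e_N$ for large $|y|$. By Theorem \ref{weak}, $\n u=e_N$ on every horizontal hyperplane above $K$, and by continuity also at a highest point of $K$. There $n=-e_N$, which contradicts the boundary condition.

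\smallskip\noindent{\em Step 2:} proof of (i) and (ii).

Since $\hat q<1$, \eqref{a1} gives $(j(t)-j(q))(t-q)\ge c(t-q)^2$ for $t\in[0,1]$ and $q\le\hat q$. By \eqref{mon} and \eqref{en}, the family $v_q$ is bounded in $\X$. Together with \eqref{C2}, this shows that every sequence $q\uparrow\hat q$ has a subsequence along which $u_q$ converges in $\cC^1_{loc}(\oOm)$ to a flow $u$ with speed $\hat q$ and Lipschitz gradient. By uniqueness the whole family converges. The field $\n u-\hat qe_N$ is Lipschitz and square integrable, so it tends to $0$ at infinity. This proves (i) and the compactness of $\Sigma$.

If $\Sigma$ were empty, then $\hat q\in\mathcal I$, and Lemma \ref{open} would contradict the definition of $\hat q$. Suppose that $x_0\in\Sigma\cap\Om$, let $e=\n u(x_0)$, and let $D$ be the component of $(x_0+e^\perp)\cap\Om$ containing $x_0$. By Theorem \ref{weak}, $\n u=e$ on $\overline D$. So $D$ is bounded, and its relative boundary is a nonempty subset of $\Sigma\cap\de K$. Thus $\Sigma$ meets $\de K$ in all cases. The smoothness of $u$ outside $\Sigma$ is part of Theorem \ref{weak}.

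\smallskip\noindent{\em Step 3:} proof of (iii).

Let $K$ be star-shaped with respect to the origin. Since $n$ points into $K$, we have $x\cdot n\le0$ on $\de K$. Suppose that there is a set $D$ as in Step 2, and let $x_*$ maximize $|x-(x\cdot e)e|$ on $\overline D$. Then $z_*:=x_*-(x_*\cdot e)e\ne0$ and $x_*\in\de K$. The boundary condition gives $e\cdot n(x_*)=0$. So $\de K$ is transversal to $x_0+e^\perp$ at $x_*$, and near this point $D$ is a smooth domain of the hyperplane, with outer normal $n(x_*)$ at $x_*$. By maximality $n(x_*)=z_*/|z_*|$. Hence $x_*\cdot n(x_*)=|z_*|>0$, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BMP} L. Baldelli, J. Mederski, A. Pomponio, {\em Normalized solutions to Born-Infeld and quasilinear problems}, arXiv preprint (2023).

\bibitem{BS} R. Bartnik, L. Simon, {\em Spacelike hypersurfaces with prescribed boundary values and mean curvature}, Comm. Math. Phys. 87 (1982), 131--152.

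\bibitem{Bers54} L. Bers, {\em Existence and uniqueness of a subsonic flow past a given profile}, Comm. Pure Appl. Math. 7 (1954), 441--504.

\bibitem{Bers58} L. Bers, {\em Mathematical Aspects of Subsonic and Transonic Gas Dynamics}, Wiley, 1958.

\bibitem{BDD} D. Bonheure, C. De Coster, A. Derlet, {\em Infinitely many radial solutions of a mean curvature equation in Lorentz-Minkowski space}, Rend. Istit. Mat. Univ. Trieste 44 (2012), 259--284.

\bibitem{Bony} J.-M. Bony, {\em Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es}, Ann. Inst. Fourier 19 (1969), 277--304.

\bibitem{CC} L. A. Caffarelli, X. Cabr\'e, {\em Fully Nonlinear Elliptic Equations}, Amer. Math. Soc., 1995.

\bibitem{CDSW} G.-Q. Chen, C. M. Dafermos, M. Slemrod, D. Wang, {\em On two-dimensional sonic-subsonic flow}, Comm. Math. Phys. 271 (2007), 635--647.

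\bibitem{CHW} G.-Q. Chen, F.-M. Huang, T.-Y. Wang, {\em Subsonic-sonic limit of approximate solutions to multidimensional steady Euler equations}, Arch. Ration. Mech. Anal. 219 (2016), 719--740.

\bibitem{CF} M. Colombo, A. Figalli, {\em Regularity results for very degenerate elliptic equations}, J. Math. Pures Appl. 101 (2014), 94--117.

\bibitem{DS} D. De Silva, O. Savin, {\em Minimizers of convex functionals arising in random surfaces}, Duke Math. J. 151 (2010), 487--532.

\bibitem{DO} G.-C. Dong, B. Ou, {\em Subsonic flows around a body in space}, Comm. Partial Differential Equations 18 (1993), 355--379.

\bibitem{DXY} L. Du, Z. Xin, W. Yan, {\em Subsonic flows in a multi-dimensional nozzle}, Arch. Ration. Mech. Anal. 201 (2011), 965--1012.

\bibitem{FG} R. Finn, D. Gilbarg, {\em Three-dimensional subsonic flows, and asymptotic estimates for elliptic partial differential equations}, Acta Math. 98 (1957), 265--296.

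\bibitem{GS} D. Gilbarg, M. Shiffman, {\em On bodies achieving extreme values of the critical Mach number, I}, J. Rational Mech. Anal. 3 (1954), 209--230.

\bibitem{GT} D. Gilbarg, N. S. Trudinger, {\em Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem{HWW} F. Huang, T. Wang, Y. Wang, {\em On multi-dimensional sonic-subsonic flow}, Acta Math. Sci. Ser. B 31 (2011), 2131--2140.

\bibitem{LU} O. A. Ladyzhenskaya, N. N. Ural'tseva, {\em Linear and Quasilinear Elliptic Equations}, Academic Press, 1968.

\bibitem{LTU} P.-L. Lions, N. S. Trudinger, J. I. E. Urbas, {\em The Neumann problem for equations of Monge-Amp\`ere type}, Comm. Pure Appl. Math. 39 (1986), 539--563.

\bibitem{Mo} C. Mooney, {\em Minimizers of convex functionals with small degeneracy set}, Calc. Var. Partial Differential Equations 59 (2020), Paper No. 74.

\bibitem{Sh} M. Shiffman, {\em On the existence of subsonic flows of a compressible fluid}, J. Rational Mech. Anal. 1 (1952), 605--652.

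\bibitem{Tr} M. Troisi, {\em Teoremi di inclusione per spazi di Sobolev non isotropi}, Ricerche Mat. 18 (1969), 3--24.

\bibitem{WX16} C. Wang, Z. Xin, {\em On sonic curves of smooth subsonic-sonic and transonic flows}, SIAM J. Math. Anal. 48 (2016), 2414--2453.

\bibitem{WX21} C. Wang, Z. Xin, {\em Regular subsonic-sonic flows in general nozzles}, Adv. Math. 380 (2021), 107578.

\bibitem{XX} C. Xie, Z. Xin, {\em Global subsonic and subsonic-sonic flows through infinitely long nozzles}, Indiana Univ. Math. J. 56 (2007), 2991--3023.

\end{thebibliography}

\end{document}
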